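\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{propos}[subsection]{Proposition}
\def\R{\mathbb R}
\def\SL{{\rm SL}}
\def\SO{{\rm SO}}
\def\Ad{\operatorname{Ad}}
\def\vol{\operatorname{vol}}
\def\Leb{\operatorname{Leb}}
\def\Lie{\operatorname{Lie}}
\def\rf{\mathfrak r}
\def\vf{\mathfrak v}
\def\ve{\varepsilon}
\def\Sob{\mathcal S}
\def\Pop{\mathsf P}
\def\bL{\mathbf L}

\begin{document}
\title{Orbit closure theorems without a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a random closed subset of $G/H$ with a $G$-invariant law is almost surely discrete or all of $G/H$, when $G/H$ is a de Sitter or anti-de Sitter space of dimension at least three, or the space of indefinite ternary quadratic forms. For these groups, this extends the orbit closure theorems of Margulis, Ratner, and Shah from quotients by lattices to all probability preserving actions. In particular, a version of the Oppenheim conjecture holds for every $\SL_3(\R)$-invariant random subset of $\R^3$.

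The proof combines decoupling, which yields an estimate with a polynomial rate in an arbitrary action, with mass transport. No spectral gap is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a lattice in a Lie group $G$, and let $H\subset G$ be generated by unipotent one-parameter subgroups. By Ratner's theorem~\cite{Ra}, the closure of every $H$-orbit in $G/\Gamma$ is homogeneous. Two of its best known cases are Margulis' earlier solution of the Oppenheim conjecture~\cite{Ma,DM}, and the theorem, due also to Shah~\cite{Sh}, that a geodesic hyperplane in a finite volume hyperbolic manifold of dimension at least three is closed or dense.

These results have since been developed in two directions. One is effectivity. Lindenstrauss and Mohammadi~\cite{LM} proved density with a polynomial rate in arithmetic quotients of $\SL_2(\mathbb C)$ and $\SL_2(\R)\times\SL_2(\R)$, and polynomial equidistribution theorems followed~\cite{LMW,Ya,LMWY,LMY}. The other is infinite volume. Here rigidity fails in general, but McMullen, Mohammadi, and Oh~\cite{MMO} proved it for a class of manifolds whose geometry forces orbits to return to a compact set.

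A lattice is also the simplest example of a random object whose law is $G$-invariant. Others are invariant random subgroups and unimodular random manifolds~\cite{7s,AB}, invariant percolations~\cite{BJST}, and invariant point processes~\cite{RSW,FM}. These are far from being classified, and they need not be limits of lattices~\cite{Ge}. It is natural to ask whether rigidity of orbits is a property of lattices, or a consequence of the invariant probability measure alone. Ergodicity does not answer this, since it describes almost every $H$-orbit and the question is about all of them.

In this paper, we show that in the cases mentioned above the invariant measure is enough. Throughout, $(G,H)$ is one of the following pairs.
\begin{itemize}
\item[(I)] $G=\SO(n,1)^\circ$ or $\SO(n-1,2)^\circ$, and $H=\SO(n-1,1)^\circ$, where $n\geq3$.
\item[(II)] $G=\SL_3(\R)$ or ${\rm SU}(2,1)$, and $H=\SO(2,1)^\circ$.
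\end{itemize}
For $n=3$, the pairs in (I) are those of~\cite{LM}, up to center. Closed subsets of $G/H$ form a compact metrizable space in the Chabauty--Fell topology, and a random closed set is a Borel probability measure on this space.

Our main theorem is as follows.

\begin{thm}\label{thm:main}
Let $Z$ be a random closed subset of $G/H$ whose law is $G$-invariant. Then almost surely, $Z$ is discrete or $Z=G/H$.
\end{thm}

For example, a M\"obius invariant random closed family of circles in the sphere is locally finite or contains every circle. This is false for $n=2$, as one sees from the geodesics in a closed hyperbolic surface which avoid a small ball.

Theorem~\ref{thm:main} has the following dynamical form.

\begin{thm}\label{thm:action}
Let $G$ act continuously on a Polish space $X$, with an ergodic invariant probability measure $\mu$. Then for $\mu$-a.e.\ $x$, both of the following hold.
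\begin{enumerate}
\item For every open set $O$ with $\mu(O)>0$, the set $\{Hg: Hgx\cap O=\emptyset\}$ is closed and discrete in $H\backslash G$.
\item For all but countably many cosets $Hg$, we have $\overline{Hgx}=\operatorname{supp}\mu$.
\end{enumerate}
\end{thm}

When $X=G/\Gamma$, this says that every $H$-orbit is closed or dense. A similar dichotomy for invariant random subsets of compact spaces is studied in~\cite{KS,KKL}. We expect Theorem~\ref{thm:main} to hold whenever $G$ is simple and $H$ is a maximal connected subgroup which is semisimple without compact factors; this is not proved here.

\subsection*{The main proposition}
The classical arguments follow two nearby orbits until they drift apart, and pass to a limit. In the space of closed subsets this limit may be $G/H$ itself, and then nothing is learned. Indeed, $G/H$ lies in the support of as simple a law as the Poisson process. So we must show that every point of $Z$, viewed as an $H$-orbit, returns often to regions where $Z$ looks typical. For lattices, returns come from the nondivergence theorems of Dani and Margulis, which rest on the structure of cusps. The next proposition is our substitute.

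Write $\Lie(G)=\Lie(H)\oplus\rf$ with $\rf$ invariant under $H$, and let $B_\alpha$ be the open ball of radius $\alpha$ in $\rf$. The group $H$ acts on the hyperbolic space $\mathbb H^{q+1}$, where $q=n-2$ in (I) and $q=1$ in (II). Let $H_m$ be the set of elements which move a base point by at most $m$; its volume is $\asymp e^{qm}$ for $m\geq1$. The small constant $\beta$ is fixed in \S\ref{sec:notation}.

\begin{propos}[Main Proposition]\label{prop:main}
Let $X$ be a compact metrizable $G$-space with an ergodic invariant probability measure $\mu$, and let $Y\subset X$ be closed and $H$-invariant with $\mu(Y)<1$. Let $0<\eta<\alpha\leq\beta$, and let $W$ be a Borel set of positive measure such that
\begin{equation}\label{eq:gap}
\exp(w)x\notin Y\qquad\text{whenever $x\in W$ and $\alpha-\eta<\|w\|<\alpha$.}
\end{equation}
For every $\ve>0$ there is a Borel set $W'\subset W$ of positive measure such that for all large $m$ and \emph{every} $y\in Y\cap\exp(B_\alpha)W'$,
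\[
\int_{H_m}\Leb\{w\in B_\alpha:\exp(-w)hy\in W'\}\,dh\geq e^{(1-\ve)qm}.
\]
\end{propos}

The proof of Theorem~\ref{thm:main} has three steps.
\begin{enumerate}
\item In \S\ref{sec:dec}, we show that in any probability preserving action, expanding translates of a measure with positive dimension transversal to $H$ become almost invariant under a horospherical subgroup of $G$, at a polynomial rate.
\item In \S\ref{sec:nondiv}, we repeatedly delete from $W$ the points near which some orbit in $Y$ has too few returns. If everything were deleted, the offending orbits would rarely meet one another. They would then have positive transversal dimension, and by the first step they would leave $Y$. This leads to Proposition~\ref{prop:main}.
\item The proportion of returns we obtain is only $e^{-\ve qm}$, but the error in the first step is smaller still. In \S\ref{sec:box} we deduce that $Y$ has small transversal box dimension. In \S\ref{sec:proof} we show that very close pairs of orbits would produce more orbits than this allows.
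\end{enumerate}
Thus the polynomial rate is essential to the proof, although the theorem is qualitative.

The passage from transversal dimension to horospherical invariance follows the scheme of~\cite{LM}, whose last step is due to Venkatesh~\cite{Ve}. Decoupling has entered this subject through projection theorems~\cite{GGW,LMWY}; here it is applied to the averages directly. The use of mass transport to find a core which survives deletion comes from invariant percolation~\cite{Ha,BLPS}. Proposition~\ref{prop:main} plays the role that thick recurrence plays in~\cite{MMO}.

\subsection*{Values of quadratic forms}
The case $G=\SL_3(\R)$ has the following consequence.

\begin{thm}\label{thm:opp}
Let $\Lambda$ be a nonempty random closed subset of $\R^3\setminus\{0\}$ whose law is $\SL_3(\R)$-invariant. Almost surely, $Q(\Lambda)$ is dense in $\R$ for every nondegenerate indefinite quadratic form $Q$ outside countably many proportionality classes. More precisely, for every nonempty open interval $I$, the indefinite forms of determinant $1$ with $Q(\Lambda)\cap I=\emptyset$ form a closed discrete set.
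\end{thm}

If $\Lambda$ consists of the nonzero vectors of a Haar random lattice, the exceptions are the multiples of forms which are rational on it, by Margulis' theorem. So countably many exceptions do occur. We make no assumption on the intensity or the correlations of $\Lambda$.

\subsection*{Totally geodesic hyperplanes}
Benjamini, Jonasson, Schramm, and Tykesson~\cite{BJST} showed that an invariant random subset of $\mathbb H^2$ may contain a fractal family of geodesics, and that in higher dimensions the Poisson Boolean model contains no planes. For hyperplanes, we can treat all invariant sets.

\begin{thm}\label{thm:planes}
Let $n\geq3$ and $G=\SO(n,1)^\circ$.
\begin{enumerate}
\item If $E\neq\mathbb H^n$ is a $G$-invariant random closed subset of $\mathbb H^n$, then almost surely the hyperplanes contained in $E$ form a locally finite family.
\item Let $\Gamma$ be a discrete ergodic invariant random subgroup of $G$ with law $\mu$. Almost surely, every $g\in G$ satisfies one of the following: the $\Gamma$-orbit of the hyperplane $g^{-1}\mathbb H^{n-1}$ is locally finite, or the $H$-conjugates of $g\Gamma g^{-1}$ are dense in $\operatorname{supp}\mu$. The latter holds for all but countably many hyperplanes.
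\end{enumerate}
\end{thm}

In other words, a hyperplane in an ergodic unimodular random hyperbolic manifold is either closed, or it comes arbitrarily close to seeing every local geometry that the manifold has.

\section{Notation and preliminaries}\label{sec:notation}

We write $A\ll B$ if $|A|\leq CB$ for a constant $C$, and $A\asymp B$ if $A\ll B\ll A$. The groups $G$ and $H$ are unimodular, and $\vol$ denotes Haar measure on either.

\subsection*{The group $H$}
Let $|h|$ be the distance by which $h$ moves the base point, and let $K$ be the stabilizer of that point. Let $\{a_t\}$ be a one-parameter subgroup with $|a_t|=|t|$. Its horospherical subgroups in $H$ are $U=\{u_r\}$ and $\{u^-_r\}$, where $r\in\R^q$ and $a_tu_ra_{-t}=u_{e^tr}$. The usual bound for the intersection of two hyperbolic balls gives
\begin{equation}\label{eq:lens}
\vol(H_m\cap H_{m'}h)\ll e^{q(m+m'-|h|)/2}.
\end{equation}

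\subsection*{Lie algebras and norms}
Fix a $K$-invariant norm on $\Lie(G)$. We have $\|\Ad(h)\|\ll e^{2|h|}$. Put $d=\dim\rf$. The eigenvalues of $\Ad(a_t)$ on $\rf$ are $e^{jt}$ with $|j|\leq\kappa$, where $(d,\kappa)=(q+2,1)$ in (I) and $(d,\kappa)=(5,2)$ in (II). We write $w=(w_j)$ accordingly.

For $j\geq1$ the eigenspace is a line $\R e_j$. These lines span an abelian subalgebra $\vf$, and $N=U\exp(\vf)$ is the expanding horospherical subgroup of $a_1$ in $G$. In (II), $e_2$ is central in $\Lie(N)$.

For $k\geq1$, let $\xi_k(r,w)=(\Ad(u_r)w)_k$. In suitable coordinates,
\begin{equation}\label{eq:xi}
\begin{aligned}
\xi_1(r,w)&=w_1+c\langle r,w_0\rangle+c'|r|^2w_{-1}&&\text{in (I)},\\
\xi_k(r,w)&=w_k+\textstyle\sum_{i=1}^{k+2}c_{k,i}\,r^iw_{k-i}&&\text{in (II)},
\end{aligned}
\end{equation}
where all the constants are nonzero.

Fix $\beta>0$ so small that $\Leb(B_\beta)\leq1$ and that $(w,h)\mapsto\exp(w)h$ is a diffeomorphism from $B_{10\beta}\times H$ onto an open subset of $G$, in which Haar measure is $\asymp dw\,dh$. The same then holds for $(w,h)\mapsto h\exp(w)$.

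\begin{lemma}\label{lem:linear}
For $0\neq v\in\rf$ and $A\geq1$, we have
\[
\vol\{h\in H_m:\|\Ad(h)v\|\leq A\|v\|\}\ll_A e^{(q-\frac12)m}.
\]
\end{lemma}

\begin{proof}
If $h=k'a_tk$, then $\|\Ad(h)v\|\gg e^{\kappa t}|(\Ad(k)v)_\kappa|$. The function $k\mapsto(\Ad(k)v)_\kappa$ has supremum $\asymp\|v\|$. It is an affine function on the sphere $S^q$ in (I), and a trigonometric polynomial of degree at most $2$ in (II). In both cases it is $\ll e^{-\kappa t}\|v\|$ only on a set of measure $\ll e^{-t/2}$. Now integrate against $e^{qt}dt$.
\end{proof}

\subsection*{Averaging operators}
From here until the end of the proof of Theorem~\ref{thm:main}, $X$, $\mu$, and $Y$ are as in Proposition~\ref{prop:main}. The action need not be free.

For $v\in\Lie(G)$, put $v\varphi(x)=\frac{d}{d\tau}\varphi(\exp(\tau v)x)|_{\tau=0}$. We call $\varphi$ smooth if it and all its iterated derivatives exist and are continuous. Let $\Sob_\ell(\varphi)$ be the largest supremum norm of a derivative of order at most $\ell$ along a fixed basis. Since $\mu(Y)<1$, we may fix a smooth function $f\geq0$ with
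\[
f|_Y=0\qquad\text{and}\qquad\mu(f)>0.
\]
Fix also a smooth compactly supported probability density $\chi_N$ on $N$, and put
\[
F_t\varphi(x)=\int_{[0,1]^q}\varphi(a_tu_rx)\,dr,\qquad
\Pop\varphi(x)=\int_N\chi_N(n)\varphi(a_1nx)\,dn.
\]

\begin{lemma}\label{lem:P}
Let $\varphi$ be smooth.
\begin{enumerate}
\item $\Sob_\ell(\Pop^k\varphi)\ll_\ell\Sob_\ell(\varphi)$, uniformly in $k$.
\item For every compact $\mathcal C\subset G$, we have $\sup_{g\in\mathcal C}|\Pop^k\varphi(gx)-\mu(\varphi)|\to0$ in $L^1(\mu)$ as $k\to\infty$.
\item $|F_t\varphi(u_s^-x)-F_t\varphi(x)|\ll|s|\,\Sob_1(\varphi)$ for all $t\geq0$ and all small $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Pop^k\varphi(x)=\int\chi_k(n)\varphi(a_knx)\,dn$, where $\chi_k$ is an average of left translates of $\chi_N$ by elements of a fixed compact set. So the $\chi_k$ have uniformly bounded supports and derivatives.

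For $g$ near $e$, write $ng=pn'$ with $n'\in N$ and $p$ in the opposite parabolic subgroup, and take $n'$ as the variable. Conjugation by $a_k$ does not expand $p$, and (1) follows. The same decomposition of $u_ru_s^-$ gives (3).

By Moore's theorem~\cite{Mo}, $N$ acts ergodically. If $\varphi=\varphi'-\varphi'\circ n_0$ with $n_0\in N$, then $\Pop^k\varphi\to0$ in $L^2$, because $a_{-k}n_0a_k\to e$. Such functions span a dense subspace of the functions of mean zero. Hence $\Pop^k\varphi\to\mu(\varphi)$ in $L^2$. Together with the uniform Lipschitz bound from (1), this gives (2).
\end{proof}

We use the following theorem of Bourgain and Demeter~\cite{BD} and Bourgain, Demeter, and Guth~\cite{BDG}. For this formulation in the case of curves, see also~\cite{GLYZ}.

\begin{thm}[Decoupling]\label{thm:dec}
Let $\gamma(r)=(r,|r|^2)$ on $[0,1]^q$, with $n=2$ and $p=2(q+2)/q$; or let $\gamma(r)=(r,\ldots,r^n)$ on $[0,1]$, with $p=n(n+1)$. Partition the domain into dyadic cubes $I$ of side $\delta$, and let $f_I$ have Fourier support in the $A\delta^n$-neighborhood of $\gamma(I)$. Then for every $\ve>0$,
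\[
\Bigl\|\sum_If_I\Bigr\|_p\ll_{\ve,A}\delta^{-\ve}\Bigl(\sum_I\|f_I\|_p^2\Bigr)^{1/2}.
\]
\end{thm}

Finally, a Borel subset of a product of Polish spaces with $\sigma$-compact sections has a Borel projection and a Borel selector~\cite[Thm.~18.18]{Ke}. This justifies all the measurable choices below.

\section{From positive dimension to almost invariance}\label{sec:dec}

For a probability measure $\sigma$ on $X$ and $b>0$, put $\sigma^b=\int_{B_b}\exp(w)_*\sigma\,dw$. We say that $\sigma$ is \emph{$\theta$-diffuse at time $t$} if for every $b\leq e^{-t/2}$, the measure $\sigma^b$ has a density $\rho_b$ with respect to $\mu$, and
\[
\int\rho_b^2\,d\mu\leq e^{-\theta t}b^d.
\]
We say that $\sigma$ is \emph{$(c,\ell)$-horospherical at time $t$} if
\[
|\sigma(F_{t+1}\varphi)-\sigma(F_t\Pop\varphi)|\leq e^{-ct}\Sob_\ell(\varphi)\qquad\text{for all smooth $\varphi$}.
\]

\begin{propos}\label{prop:dec}
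For every $\theta>0$ there exist $c>0$, $\ell$, and $t_0$, depending only on $\theta$ and $G$, with the following property. If $t\geq t_0$ and $\sigma$ is $\theta$-diffuse at time $t$, then $\sigma$ is $(c,\ell)$-horospherical at time $t$.
\end{propos}

In this section $\ve>0$ is small, and $\ell$ and $t$ are large in terms of $\ve$. Let $\delta\asymp e^{-\ve t}$ be a power of $2$, and put $s_0=\log(1/\delta)$. Implied constants may depend on $\ve$ and $\ell$, but the exponents denoted by $C$ depend only on $G$.

\subsection*{Multipliers}
For $M\in C_c^\infty(\R^\kappa)$, write $M(\lambda)=\int_\vf\check M(v)e^{i\lambda\cdot v}dv$ and put
\[
M(D)\varphi(x)=\int_\vf\check M(v)\varphi(\exp(v)x)\,dv.
\]
As $\vf$ is abelian, composing these operators multiplies the symbols. We say that $M$ is \emph{adapted} to the box $\prod_j[\lambda_j^0-L_j,\lambda^0_j+L_j]$ if it is supported there and $\partial^\nu M\ll_\nu\prod_jL_j^{-\nu_j}$ for all $\nu$. In that case $\|\check M\|_1\ll1$.

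In the next two lemmas, $\Phi=M(D)\varphi$ with $M$ adapted to such a box and $\Sob_\ell(\varphi)\leq1$. We assume that
\begin{equation}\label{eq:box}
16s_0\leq s\leq t,\qquad e^{js}L_j\gg\delta^6e^s,\qquad L_j\ll1,\qquad|\lambda_j^0|\ll\delta^{-7}L_j
\end{equation}
for all $j$. Put $\Lambda_j=e^{js}\lambda_j^0$, $\bL=\max_je^{js}L_j$, and $R=\delta^{-8}e^{-s}$.

\begin{lemma}\label{lem:local}
For all $x\in X$ and $r\in[0,1]^q$, the function
\[
w\mapsto e^{-i\sum_j\Lambda_j\xi_j(r,w)}\,\Phi(a_su_r\exp(w)x)
\]
has derivatives $\partial^\nu$ of size $\ll\bL^{|\nu|}$ for $\|w\|\ll R$ and $|\nu|\leq\ell$.
\end{lemma}

\begin{proof}
Replacing $x$ by $u_rx$ and $w$ by $\Ad(u_r)w$, we may take $r=0$. Rescaling the kernel gives
\[
\Phi(a_s\exp(w)x)=\int_\vf e^{-i\Lambda\cdot v}\psi(v)\,\varphi(a_s\exp(v)\exp(w)x)\,dv.
\]
Here $\|\partial^\nu\psi\|_1\ll\bL^{|\nu|}$, and $\psi$ decays rapidly outside a ball of radius $O(\delta^{-6}e^{-s})$. A derivative in $w$ costs at most $e^{Ct}(1+\|v\|)^C$. So the part with $\|v\|\gg R$ and its derivatives are smaller than any power of $\delta$, and we may assume that $\psi$ is supported in $\|v\|\leq R$.

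Write $w=w^++w^-$, where $w^+\in\vf$ and $w^-$ has components only of weight $j\leq0$. Let $\mathfrak q$ be the complement of $\vf$ spanned by $\Lie(H)$ and these weight spaces. Near the identity we may write
\[
\exp(v)\exp(w)=\exp(y)\exp(z),\qquad y\in\mathfrak q,\quad z\in\vf,
\]
and take $z$ as the variable of integration. Then
\[
v=z-w^++E(z,w),\qquad y=w^-+E'(z,w),
\]
where $E$ and $E'$ are smooth and vanish to second order at the origin. The function in the lemma becomes
\[
\int e^{-i\Lambda\cdot z}\,e^{-i\Lambda\cdot E}\,\psi(v)\,\varphi\bigl(\exp(\Ad(a_s)y)\,a_s\exp(z)x\bigr)J(z,w)\,dz,
\]
with a smooth Jacobian $J$, and $\|z\|,\|w\|\ll R$.

By~\eqref{eq:box}, we have $e^s\geq\delta^{-16}$, $\bL\gg\delta^{-10}$, $\bL^2\gg e^s$, and $|\Lambda|\ll\delta^{-7}\bL$. Thus the first $w$-derivatives of $\Lambda\cdot E$ are $\ll|\Lambda|R\ll\bL$, and the higher ones are $\ll|\Lambda|\ll\bL^2$.

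The map $\Ad(a_s)$ has norm $\ll e^s$ on $\mathfrak q$, and it does not expand $w^-$. So $\|\Ad(a_s)y\|\ll R+e^sR^2\ll1$. Its first $w$-derivatives are $\ll1+e^sR\ll\bL$, and the higher ones are $\ll e^s\ll\bL^2$. The lemma now follows from the chain rule.
\end{proof}

\begin{lemma}\label{lem:step}
Assume in addition that for some $k$,
\begin{equation}\label{eq:dominant}
\bL+\sum_{j\neq k}|\Lambda_j|\ll\delta^5|\Lambda_k|.
\end{equation}
Let $p=2(q+2)/q$ in {\rm(I)}, and $p=(k+2)(k+3)$ in {\rm(II)}. Then
\[
\|F_s\Phi\|_{L^p(\mu)}\ll\delta^{q/2-\ve}\|F_{s-s_0}\Phi\|_{L^p(\mu)}+e^{-10dt}.
\]
\end{lemma}

\begin{proof}
Write $F_s\Phi=\sum_I\Phi_I$, where $\Phi_I$ is the integral over the cube $I=r_I+[0,\delta]^q$. Since $a_su_{r_I+\delta r}=a_{s-s_0}u_ra_{s_0}u_{r_I}$ and $\mu$ is invariant,
\begin{equation}\label{eq:selfsim}
\|\Phi_I\|_p=\delta^q\|F_{s-s_0}\Phi\|_p.
\end{equation}

Put $b=\delta^{-4}|\Lambda_k|^{-1}$; then $\delta^{-1/2}b\ll R$. By Lemma~\ref{lem:local} and~\eqref{eq:dominant}, the function
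\[
w\mapsto e^{-i\Lambda_k\xi_k(r,w)}\Phi(a_su_r\exp(w)x)
\]
has derivatives $\ll(\delta/b)^{|\nu|}$ for $\|w\|\leq\delta^{-1/2}b$. On that ball it differs by $O(\delta^{\ell/2})$ from its Taylor polynomial $T_{r,x}(w)$ of degree $\ell-1$. Moreover, $T_{r,x}(w)\ll(1+\|w\|/b)^\ell$ for all $w$.

Fix a nonzero Schwartz function $\omega$ on $\rf$ whose Fourier transform is supported in the unit ball, and put
\[
f_I(w,x)=\omega(w/b)\int_Ie^{i\Lambda_k\xi_k(r,w)}T_{r,x}(w)\,dr.
\]
For $\ell$ large in terms of $\ve$, the rapid decay of $\omega$ gives
\[
|\omega(w/b)\Phi_I(\exp(w)x)-f_I(w,x)|\ll\delta^qe^{-10dt}(1+\|w\|/b)^{-d}
\]
for all $w\in\rf$.

The Fourier transform of $f_I(\cdot,x)$ is supported within $\delta^4|\Lambda_k|$ of the set $\{\Lambda_k\xi_k(r,\cdot):r\in I\}$. Fix $x$ and the coordinates $w_j$ with $j\geq k$. By~\eqref{eq:xi}, Theorem~\ref{thm:dec} applies in the remaining coordinates after rescaling, with $n=2$ in (I) and $n=k+2\leq4$ in (II). By Minkowski's inequality, the decoupling inequality then holds in $L^p(dw\,d\mu)$ as well.

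Finally, for any function $\Psi$ on $X$, invariance of $\mu$ shows that $\omega(w/b)\Psi(\exp(w)x)$ has norm $b^{d/p}\|\omega\|_p\|\Psi\|_p$ in this space. Therefore
\[
\|F_s\Phi\|_p\ll\delta^{-\ve}\Bigl(\sum_I\|\Phi_I\|_p^2\Bigr)^{1/2}+e^{-10dt},
\]
and~\eqref{eq:selfsim} completes the proof.
\end{proof}

\subsection*{A decomposition into boxes}
Fix $\chi\in C_c^\infty((-2,2))$ which equals $1$ on $[-1,1]$, and put
\[
M_*(\lambda)=\prod_j\chi(\delta\lambda_j)-\prod_j\chi(\lambda_j/\delta).
\]
Take a smooth partition of unity in $\lambda_1$ adapted to intervals with $L_1=\delta^6$. In (II), take also one in $\lambda_2$. It consists of a central interval with $\lambda_2^0=0$ and $L_2=e^{-t}$, and of intervals with $|\lambda_2^0|\gg e^{-t}$ and $L_2=\delta^6|\lambda_2^0|$. This writes $M_*$ as a sum of $O(\delta^{-C})$ nonzero adapted multipliers. Each of them satisfies~\eqref{eq:box} with $s=t$.

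\begin{lemma}\label{lem:block}
Let $M$ be one of these multipliers, let $\Sob_\ell(\varphi)\leq1$, and put $\Phi=M(D)\varphi$. There is some $T\gg e^t$ such that
\[
\|F_t\Phi\|_{20}^{20}\ll\delta^{-C}T^{-d}\quad\text{and}\quad|F_t\Phi(\exp(w)x)-F_t\Phi(x)|\ll\delta^{-1}T\|w\|
\]
for all $x\in X$ and $w\in\rf$.
\end{lemma}

\begin{proof}
In (I), let $T=e^t$. In (II), let $T=e^{2t}A$, where $A=\max\{|\lambda_2^0|,L_2\}$; thus $e^{-t}\ll A\ll\delta^{-1}$. Lemma~\ref{lem:local} at $w=0$ bounds the first derivatives of $F_t\Phi$ along $\rf$ by $O(\delta^{-1}T)$, and this gives the second estimate.

For the first, recall that $\Phi$ is bounded. We will apply Lemma~\ref{lem:step} at most $O(1/\ve)$ times, so the factors $\delta^{-\ve}$ accumulate to at most $\delta^{-C}$.

In (I), we have $|\lambda_1^0|\gg\delta$. So Lemma~\ref{lem:step} applies at $s=t,t-s_0,\ldots$ as long as $s\geq16s_0$. Since $pq/2=d$, it gives $\|F_t\Phi\|_p^p\ll\delta^{-C}e^{-dt}$. As $p\leq20$, the claim follows.

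In (II), Lemma~\ref{lem:step} applies with $k=2$ and $p=20$ as long as $s\geq16s_0$ and $e^sA\geq\delta^{-6}$. Let $s_1$ be the first of $t,t-s_0,\ldots$ at which this fails. Then $e^{s_1}\ll\delta^{-17}A^{-1}$, and
\[
\|F_t\Phi\|_{20}^{20}\ll\delta^{-C}e^{-10(t-s_1)}\|F_{s_1}\Phi\|_{12}^{12}+e^{-100t}.
\]
Since $T^{-5}=e^{-10t}A^{-5}$, it suffices to prove
\begin{equation}\label{eq:cubic}
\|F_{s_1}\Phi\|_{12}^{12}\ll\delta^{-C}e^{-6s_1}.
\end{equation}

This is trivial if $s_1\leq30s_0$. Otherwise $A<\delta^{-6}e^{-s_1}<\delta^{24}$. Then $M=M_1(\lambda_1)M_2(\lambda_2)$ is a product of adapted multipliers, and $|\lambda_1^0|\gg\delta$. For $0\leq s\leq t$, let $\Phi^{(s)}$ be the result of applying the multiplier $M_1(\lambda_1)\chi(\delta^{-6}e^s\lambda_2)$ to $\varphi$. When $s\geq16s_0$, Lemma~\ref{lem:step} applies to $\Phi^{(s)}$ at time $s$, with $k=1$ and $p=12$.

The group $\exp(\R e_2)$ commutes with $U$ and is normalized by $a_s$. Hence applying an adapted multiplier in $\lambda_2$ alone to a function $\Psi$ increases $\|F_s\Psi\|_{12}$ by at most a bounded factor. Now $\Phi^{(s)}$ is obtained from $\Phi^{(s-s_0)}$ by such a multiplier, so
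\[
\|F_s\Phi^{(s)}\|_{12}\ll\delta^{1/2-\ve}\|F_{s-s_0}\Phi^{(s-s_0)}\|_{12}+e^{-10dt}.
\]
Iterating gives $\|F_s\Phi^{(s)}\|_{12}^{12}\ll\delta^{-C}e^{-6s}$.

Put $s_2=s_1-13s_0$. Then $2A\leq\delta^6e^{-s_2}$, so $\Phi$ is obtained from $\Phi^{(s_2)}$ by the multiplier $M_2$. By~\eqref{eq:selfsim} and the triangle inequality,
\[
\|F_{s_1}\Phi\|_{12}\leq\|F_{s_2}\Phi\|_{12}\ll\|F_{s_2}\Phi^{(s_2)}\|_{12}.
\]
This proves~\eqref{eq:cubic}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dec}]
For $v\in\Lie(N)$, we have $\varphi\circ\exp(v)-\varphi=\int_0^1v(\varphi\circ\exp(\tau v))\,d\tau$. Apply this to $\varphi\circ a_1$, and note that $F_{t+1}\varphi=F_t(\varphi\circ a_1)$. We see that it suffices to prove
\[
\sigma(F_t(v\varphi))\ll\delta\,\Sob_{\ell+1}(\varphi)
\]
for $v$ in a basis of $\Lie(N)$ and some $\ve=\ve(\theta)$. For $v\in\Lie(U)$, integration in $r$ gives the bound $O(e^{-t}\|\varphi\|_\infty)$.

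Let $v=e_k$, put $\varphi'=e_k\varphi$, and normalize $\Sob_{\ell+1}(\varphi)=1$. Then
\[
\|\varphi'-M_*(D)\varphi'\|_\infty\ll\delta.
\]
Indeed, the first term of $M_*$ is an approximate identity at scale $\delta$, and for the second we integrate by parts.

Let $\Phi=M(D)\varphi'$ be one of the $O(\delta^{-C})$ pieces, and let $T$ be as in Lemma~\ref{lem:block}. Put $b=\delta^{C_1}/T\leq e^{-t/2}$. Then
\[
\sigma(F_t\Phi)=\frac1{\Leb(B_b)}\int F_t\Phi\cdot\rho_b\,d\mu+O(\delta^{C_1-1}).
\]
Choose $C_1$, depending only on $G$, so that these errors sum to $O(\delta)$. We have
\[
\|\rho_b\|_{20/19}\leq\|\rho_b\|_1^{9/10}\|\rho_b\|_2^{1/10}\ll e^{-\theta t/20}b^{19d/20}.
\]
By H\"older's inequality and Lemma~\ref{lem:block}, the main term is thus at most a constant times $\delta^{-C}(Tb)^{-d/20}e^{-\theta t/20}$. Summing over the pieces,
\[
\sigma(F_t\varphi')\ll\delta+\delta^{-C_2}e^{-\theta t/20},
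\]
where $C_2$ depends only on $G$. It remains to take $\ve\leq\theta/(20C_2+20)$.
\end{proof}

\section{Measures supported on $Y$}\label{sec:sel}

For $x\in X$, define the compact set
\[
Z(x)=\{w\in\rf:\|w\|\leq\beta,\ \exp(w)x\in Y\}.
\]
A \emph{selection} on a Borel set $W$ of positive measure is a Borel family of probability measures $\zeta_x$ on $Z(x)$, for $x\in W$. Its \emph{measure} $\sigma$ is the law of $h\exp(w)x$, where $x$ has law $\mu(\,\cdot\mid W)$, $w$ has law $\zeta_x$, and $h$ is independent and uniform in $H_1$. Since $Y$ is $H$-invariant,
\begin{equation}\label{eq:zero}
\sigma(F_tf)=0\qquad\text{for all $t$}.
\end{equation}

\begin{lemma}\label{lem:noescape}
Given $c$, $\ell$, $j_0$, and $\mu_0>0$, there exists $j_1$ with the following property. The measure of a selection on a set of measure at least $\mu_0$ cannot be $(c,\ell)$-horospherical at all integer times in $[j_0,j_1]$.
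\end{lemma}

\begin{proof}
Suppose that $\sigma$ is $(c,\ell)$-horospherical at times $j,\ldots,j+k-1$. Telescoping, and using~\eqref{eq:zero} and Lemma~\ref{lem:P}(1), we get
\begin{equation}\label{eq:telescope}
\sigma(F_j\Pop^kf)=\sigma(F_j\Pop^kf)-\sigma(F_{j+k}f)\ll_{c,\ell,f}e^{-cj},
\end{equation}
uniformly in $k$. Fix $j\geq j_0$ for which this bound is less than $\mu(f)/2$.

The left side averages $\Pop^kf(gx)$ over $x\in W$ and over $g$ in a compact set which depends only on $j$. By Lemma~\ref{lem:P}(2), it exceeds $\mu(f)/2$ for some $k$ which depends on $j$ and $\mu_0$ but not on the selection. Put $j_1=j+k$.
\end{proof}

We will compute densities as follows. If $k_x\geq0$ is a Borel family of functions on $G$, then by invariance of $\mu$,
\begin{equation}\label{eq:density}
\int_X\int_Gk_x(g)\,\delta_{gx}\,dg\,d\mu(x)\quad\text{has density}\quad\rho(x')=\int_Gk_{g^{-1}x'}(g)\,dg.
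\end{equation}
Here $\delta_{gx}$ is a point mass.

\begin{lemma}\label{lem:frostman}
There is a constant $C$ with the following property. Let $b\leq\beta$, and suppose that every $\zeta_x$ gives mass at most $A$ to sets of diameter at most $Cb$. Then $\sigma^b$ has a density $\rho_b$, and $\int\rho_b^2\,d\mu\ll A\,\mu(W)^{-1}b^d$.
\end{lemma}

\begin{proof}
The measure $\mu(W)\sigma^b$ has the form~\eqref{eq:density}, with
\[
k_x(g)\ll\zeta_x\{w:g\in\exp(B_b)H_1\exp(w)\}.
\]
This set of $w$ has diameter $O(b)$, and $k_x$ is supported in a fixed compact set. Hence $\rho_b\ll A/\mu(W)$. Also $\int\rho_b\,d\mu\ll b^d$.
\end{proof}

The next lemma shows that condition~\eqref{eq:gap} can always be arranged.

\begin{lemma}\label{lem:gap}
Every Borel set of positive measure has a subset $W$ of positive measure which satisfies~\eqref{eq:gap} for some $\eta>0$ and some $\alpha\in(\beta/2,\beta)$.
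\end{lemma}

\begin{proof}
Suppose that for all $x$ in a set of positive measure, $Z(x)$ meets every sphere $\|w\|=\tau$ with $\beta/2<\tau<\beta$. Choose a point on each sphere, and let $\zeta_x$ be its law for uniform $\tau$. By Lemma~\ref{lem:frostman}, the measure of this selection is $\frac14$-diffuse at all large times. This contradicts Proposition~\ref{prop:dec} and Lemma~\ref{lem:noescape}.

So for a.e.\ $x$, the compact set $Z(x)$ misses one of these spheres, and hence a shell with rational radii. There are only countably many such shells.
\end{proof}

\section{Nondivergence}\label{sec:nondiv}

In this section we prove Proposition~\ref{prop:main}. Fix $\alpha$, $\eta$, and $W$ as in its statement. For a Borel set $V\subset X$, put $\widehat V=Y\cap\exp(B_\alpha)V$ and
\[
\psi_V(y)=\Leb\{w\in B_\alpha:\exp(-w)y\in V\},\qquad D_m(y,V)=\int_{H_m}\psi_V(hy)\,dh.
\]
Note that $\psi_V\leq1$, and that if $y\in Y$ and $\psi_V(hy)>0$, then $hy\in\widehat V$. The function $w\mapsto D_m(\exp(w)x,V)$ is continuous, and
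\begin{equation}\label{eq:degree}
D_m(\exp(w)x,V)\asymp\vol\{\gamma\in\exp(B_\alpha)H_m\exp(w):\gamma x\in V\}.
\end{equation}

We first obtain returns within a bounded time.

\begin{lemma}\label{lem:core}
Let $0<\ve<1/100$ and $m_0\geq1$. There exist $m_1$ and a Borel set $W'\subset W$ of positive measure such that every $y\in\widehat{W'}$ satisfies
\[
D_m(y,W')\geq e^{(1-5\ve)qm}\qquad\text{for some integer $m=m(y)\in[m_0,m_1]$}.
\]
\end{lemma}

\begin{proof}
The number $m_1$ is chosen at the end, and no constant before that point depends on it.

\emph{Deleting points.} Put $W_0=W$. Obtain $W_{i+1}$ from $W_i$ by deleting every $x$ for which some $w\in Z(x)\cap B_\alpha$ satisfies
\begin{equation}\label{eq:bad}
D_m(\exp(w)x,W_i)<e^{(1-5\ve)qm}\qquad\text{for all integers $m\in[m_0,m_1]$}.
\end{equation}
Let $W'=\bigcap_iW_i$. For $y\in\widehat{W'}$, some $m$ violates the inequality in~\eqref{eq:bad} for infinitely many $i$. Since $D_m(y,W_i)\to D_m(y,W')$, the required estimate holds. It remains to prove that $\mu(W')>0$.

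Assume that $\mu(W')=0$, and remove $W'$ from $W$. For $x\in W$, let $i(x)$ be the index with $x\in W_{i}\setminus W_{i+1}$, and let $z(x)$ be a vector $w$ as in~\eqref{eq:bad} for this index. By~\eqref{eq:gap}, $\|z(x)\|\leq\alpha-\eta$. Let $\sigma$ be the measure of the selection in which $\zeta_x$ is the point mass at $z(x)$.

\emph{The selected orbits rarely meet.} Let $\mathcal L_m$ be the set of pairs $(x,\gamma)\in W\times G$ such that $\gamma x\in W$ and
\[
\gamma\in\exp(B_\alpha)H_m\exp(z(x)),\qquad\gamma^{-1}\in\exp(B_\alpha)H_m\exp(z(\gamma x)).
\]
The involution $(x,\gamma)\mapsto(\gamma x,\gamma^{-1})$ preserves $\mathcal L_m$ and the measure $\mu\times\vol$. So at least half of the measure of $\mathcal L_m$ comes from pairs with $i(\gamma x)\geq i(x)$, that is, with $\gamma x\in W_{i(x)}$. By~\eqref{eq:degree} and~\eqref{eq:bad},
\begin{equation}\label{eq:links}
(\mu\times\vol)(\mathcal L_m)\ll e^{(1-5\ve)qm}\qquad\text{for all integers $m\in[m_0,m_1]$}.
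\end{equation}

\emph{Translates of $\sigma$ are diffuse.} For a large integer $n$, let $\sigma_n$ be the law of $u_s^-a_nu_ry$. Here $y$ has law $\sigma$, $r$ is uniform in $[0,1]^q$, and $s$ is uniform in $[0,e^{-\ve n}]^q$.

For $h$ uniform in $H_1$, the element $u_s^-a_nu_rh=a_nu^-_{e^ns}u_rh$ lies in $H_{n+C}$ for a fixed integer $C$. Its law has density $\ll e^{-(1-\ve)qn}$ on $H$. Let $b\leq e^{-10n}$. Then $\mu(W)\sigma_n^b$ has the form~\eqref{eq:density}, where $k_x=0$ for $x\notin W$, and otherwise
\[
k_x\ll e^{-(1-\ve)qn}\,1_{\exp(B_b)H_{n+C}\exp(z(x))}.
\]
By~\eqref{eq:density} and a change of variables, the density $\rho_b$ of $\sigma_n^b$ satisfies
\begin{equation}\label{eq:collision}
\mu(W)^2\int\rho_b^2\,d\mu=\int_X\int_G\int_Gk_x(g)\,k_{\gamma x}(g\gamma^{-1})\,dg\,d\gamma\,d\mu(x).
\end{equation}

Suppose that the integrand is nonzero. Write
\[
g=\exp(v_1)h_1\exp(z(x)),\qquad g\gamma^{-1}=\exp(v_2)h_2\exp(z(\gamma x)),
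\]
with $v_i\in B_b$ and $h_i\in H_{n+C}$. Then
\[
\gamma=\exp(-z(\gamma x))\cdot g_0\cdot h_2^{-1}h_1\exp(z(x)),
\]
where $g_0=h_2^{-1}\exp(-v_2)\exp(v_1)h_2$ is within $O(e^{-8n})$ of the identity. Hence
\[
\gamma=\exp(w)h\exp(z(x)),\qquad w=-z(\gamma x)+O(e^{-8n}),\quad h\in H_1h_2^{-1}h_1.
\]
For $n$ large in terms of $\eta$, we have $w\in B_\alpha$. The same argument applies to $\gamma^{-1}$, so $(x,\gamma)\in\mathcal L_m$ with $m=2n+2C+1$.

The element $h$ is determined by $(x,\gamma)$, and $h_1\in H_{n+C}\cap H_{n+C+1}h$. By~\eqref{eq:lens}, the integral~\eqref{eq:collision} is therefore
\[
\ll e^{-2(1-\ve)qn}\,b^d\int_{\mathcal L_m}e^{q(n-|h|/2)}\,d\gamma\,d\mu.
\]
Assume that $m\in[m_0,m_1]$. The part of $\mathcal L_m$ with $|h|\leq(2-8\ve)n$ contributes $\ll e^{(2-4\ve)qn}$ to the last integral, since $d\gamma\asymp dw\,dh$. By~\eqref{eq:links}, the rest contributes $\ll e^{4\ve qn}e^{(2-10\ve)qn}$. So for $n$ large in terms of $\mu(W)$ and $\ve$,
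\begin{equation}\label{eq:diffuse}
\int\rho_b^2\,d\mu\leq e^{-\ve n}b^d\qquad\text{for all $b\leq e^{-10n}$}.
\end{equation}

\emph{The contradiction.} Let $j$ be a large integer, and put $n=\lfloor j/30\rfloor$. If $j\leq m_1$, then~\eqref{eq:diffuse} holds, so $\sigma_n$ is $\frac{\ve}{60}$-diffuse at time $j-n$. Thus Proposition~\ref{prop:dec} applies to it.

By Lemma~\ref{lem:P}(3) and the identity $a_{t-n}u_{r'}a_nu_r=a_tu_{r+e^{-n}r'}$, we have
\[
\sigma_n(F_{t-n}\varphi)=\sigma(F_t\varphi)+O(e^{-\ve n}\Sob_1(\varphi))\qquad\text{for all $t\geq n$}.
\]
Hence $\sigma$ is $(c,\ell)$-horospherical at all integer times in $[j_0,m_1]$. Here $c$, $\ell$, and $j_0$ depend only on $G$, $\ve$, $\eta$, $m_0$, and $\mu(W)$. We now choose $m_1$ to be at least the number $j_1$ which Lemma~\ref{lem:noescape} provides for these data, and obtain a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
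We may assume $\ve<1/100$. Apply Lemma~\ref{lem:core} with $m_0$ large in terms of $\ve$. We concatenate returns, using a weight which accounts for backtracking. Put
\[
\phi_m(h)=e^{\frac{3q}4(m-|h|)}1_{H_m}(h),\qquad S_m(y)=\int_H\phi_m(h)\psi_{W'}(hy)\,dh,
\]
and let $S_m$ be the infimum of $S_m(y)$ over $y\in\widehat{W'}$.

The convolution $\phi_{m-m'}*1_{H_{m'}}$ is supported in $H_m$. By~\eqref{eq:lens}, its value at $h\in H_m$ is
\[
\ll\sum_{i\geq|h|-m'}e^{\frac{3q}4(m-m'-i)}e^{\frac q2(m'+i-|h|)}\ll\phi_m(h).
\]
Let $y\in\widehat{W'}$, $m'=m(y)$, and $m\geq2m_1$. We deduce that
\[
S_m(y)\gg\int_{H_{m'}}\psi_{W'}(hy)S_{m-m'}(hy)\,dh\geq e^{(1-5\ve)qm'}S_{m-m'}.
\]
The implied constant depends only on $H$, and is absorbed by $e^{\ve qm_0}$. Since $S_m\geq1$ for $m\in[m_1,2m_1]$, induction gives
\[
S_m\geq e^{(1-6\ve)q(m-2m_1)}\qquad\text{for all $m\geq m_1$}.
\]

The elements with $|h|\leq(1-28\ve)m$ contribute only $O(e^{(1-7\ve)qm})$ to $S_m(y)$. On the others, $\phi_m\leq e^{21\ve qm}$. Hence $D_m(y,W')\geq e^{(1-28\ve)qm}$ for all large $m$, uniformly in $y$. As $\ve$ was arbitrary, the proposition follows.
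\end{proof}

\section{A bound for the transversal dimension}\label{sec:box}

Keep $\alpha$, $\eta$, and $W$ as above. Let $\mathcal N_x(m)$ be the largest cardinality of an $e^{-m}$-separated subset of $Z(x)\cap B_\alpha$.

\begin{propos}\label{prop:box}
For every $\theta>0$, there exist a Borel set $W''\subset W$ of positive measure and a constant $A$ such that $\mathcal N_x(m)\leq Ae^{\theta m}$ for all $x\in W''$ and $m\in\mathbb N$.
\end{propos}

\begin{proof}
Fix $C$ so that $a_tu_rH_1\subset\{h:\,||h|-t|\leq C\}$ for all $t\geq0$ and $r\in[0,1]^q$. By Lemma~\ref{lem:P}(2), we may shrink $W$ and find $k$ so that
\begin{equation}\label{eq:holes}
\Pop^kf\geq\mu(f)/2\qquad\text{on $H_{C+1}\exp(B_\beta)W$}.
\end{equation}
Let $c$ be given by Proposition~\ref{prop:dec} for $\theta/8$. Apply Proposition~\ref{prop:main} with $\ve=\min\{\frac c{2q},\frac18\}$ to obtain $W'$.

Put $E_m=\{x\in W':\mathcal N_x(m)\geq e^{\theta m}\}$. By the Borel--Cantelli lemma, it suffices to show that $\mu(E_m)<m^{-2}$ for all large $m$.

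Suppose that $m$ is large and $\mu(E_m)\geq m^{-2}$. For $x\in E_m$, let $\zeta_x$ be uniform on an $e^{-m}$-separated subset of $Z(x)\cap B_\alpha$ with $\lceil e^{\theta m}\rceil$ elements. Let $\sigma$ be the measure of this selection. By Lemma~\ref{lem:frostman}, it is $\frac\theta8$-diffuse at all times in $[3m,4m+k]$. So Proposition~\ref{prop:dec} and~\eqref{eq:telescope} give
\begin{equation}\label{eq:upper}
\sum_{3m<t\leq4m}\sigma(F_t\Pop^kf)\ll me^{-3cm}.
\end{equation}

For a lower bound, fix $y\in\widehat{W'}$. Let $K_t$ be the set of $k_2\in K$ such that $k_1a_{t'}k_2y\in\widehat{W'}$ for some $k_1\in K$ and $t'\in[t-1,t]$. In polar coordinates,
\[
\int_{H_t\setminus H_{t-1}}\psi_{W'}(hy)\,dh\ll e^{qt}\vol_K(K_t).
\]
For $h$ uniform in $H_1$, the law of $a_tu_rh$ is right $K$-invariant. So with probability $\vol_K(K_t)$ or more, the point $a_tu_rhy$ lies in $H_{C+1}\widehat{W'}$, where~\eqref{eq:holes} holds. Recall also that $\Pop^kf\geq0$. Summing over $t$ and averaging over $y$, we find that the left side of~\eqref{eq:upper} is
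\[
\gg e^{-4qm}\bigl(e^{4(1-\ve)qm}-\vol(H_{3m})\bigr)\gg e^{-4\ve qm}\geq e^{-2cm}.
\]
This contradicts~\eqref{eq:upper} when $m$ is large.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{propos}\label{prop:finite}
The set $Z(x)\cap B_{\beta/2}$ is finite for $\mu$-a.e.\ $x$.
\end{propos}

\begin{proof}
Suppose not. Apply in turn Lemma~\ref{lem:gap}, Proposition~\ref{prop:box} with $\theta=1/240$, and Proposition~\ref{prop:main} with $\ve=1/(10q)$. We obtain a set $V$ of positive measure which satisfies~\eqref{eq:gap} and has the following properties.
\begin{itemize}
\item For every $x\in V$, the set $Z(x)\cap B_\alpha$ is infinite.
\item $\mathcal N_x(12m)^2\ll e^{m/10}$, uniformly for $x\in V$.
\item $D_m(y,V)\geq e^{(q-\frac1{10})m}$ for all $y\in\widehat V$ and all large $m$.
\end{itemize}

For nearby $w,\tilde w\in B_\beta$, define $v(w,\tilde w)\in\rf$ near $0$ by
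\[
H\exp(v(w,\tilde w))\exp(w)=H\exp(\tilde w).
\]
This is a smooth function, and $\|v(w,\tilde w)\|\asymp\|w-\tilde w\|$.

Let $E_m$ be the set of $x\in V$ for which $Z(x)\cap B_\alpha$ contains points $w_x,\tilde w_x$ at a distance between $e^{-10(m+1)}$ and $e^{-10m}$. Every $x\in V$ lies in infinitely many $E_m$. We will show that $\sum_m\mu(E_m)<\infty$, which is a contradiction.

Let $m$ be large, and put $v_x=v(w_x,\tilde w_x)$ for $x\in E_m$. Let $\mathcal M$ be the set of pairs $(x,\gamma)\in E_m\times G$ such that $\gamma x\in V$ and
\[
\gamma=\exp(-w)h\exp(w_x),\qquad w\in B_\alpha,\quad h\in H_m,\quad\|\Ad(h)v_x\|\geq\|v_x\|.
\]
By~\eqref{eq:degree} and Lemma~\ref{lem:linear},
\begin{equation}\label{eq:sent}
(\mu\times\vol)(\mathcal M)\gg\mu(E_m)\,e^{(q-\frac1{10})m}.
\end{equation}

We now fix $x'\in V$, and bound the volume of the set of $\gamma$ such that $(x,\gamma)\in\mathcal M$ for $x=\gamma^{-1}x'$. Put $v'=\Ad(h)v_x$, so that $e^{-10m}\ll\|v'\|\ll e^{-8m}$. Both of the points
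\[
\exp(w)x'=h\exp(w_x)x\qquad\text{and}\qquad\exp(v')\exp(w)x'=h\exp(v_x)\exp(w_x)x
\]
lie in $Y$. Thus $w\in Z(x')$, and $\|w\|\leq\alpha-\eta$ by~\eqref{eq:gap}. It follows that $v'=v(w,\tilde w)$ for some $\tilde w\in Z(x')\cap B_\alpha$.

Fix a maximal $e^{-12m}$-separated subset of $Z(x')\cap B_\alpha$. Let $p$ and $\tilde p$ be points of it within $e^{-12m}$ of $w$ and $\tilde w$, and put $v^\circ=v(p,\tilde p)=v'+O(e^{-12m})$. Since $\|\Ad(h^{-1})\|\ll e^{2m}$, we have
\[
\|\Ad(h^{-1})v^\circ\|\ll e^{-10m}\ll\|v^\circ\|\qquad\text{and}\qquad\gamma\in\exp(-p)\,hH_1\exp(B_{2\beta}).
\]
By Lemma~\ref{lem:linear}, the elements $\gamma$ which correspond to a given pair $(p,\tilde p)$ have volume $\ll e^{(q-\frac12)m}$. There are $\ll e^{m/10}$ such pairs.

The map $(x,\gamma)\mapsto(\gamma x,\gamma)$ preserves $\mu\times\vol$. Integrating over $x'$, we therefore get $(\mu\times\vol)(\mathcal M)\ll e^{(q-\frac25)m}$. Comparing with~\eqref{eq:sent} gives $\mu(E_m)\ll e^{-3m/10}$.
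\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $X$ be the space of closed subsets of $G/H$, and let $\mu$ be the law of $Z$. By ergodic decomposition, we may assume that $\mu$ is ergodic and is not the point mass at $G/H$.

The set $Y=\{x\in X:eH\in x\}$ is closed and $H$-invariant. If $\mu(Y)=1$, then by invariance $Z$ would almost surely contain a fixed countable dense set, and so be all of $G/H$. Hence $\mu(Y)<1$.

By Proposition~\ref{prop:finite}, $Z$ almost surely meets the open set $\exp(B_{\beta/2})H$ in finitely many points. By invariance, the same holds for each translate of this open set. Countably many translates cover $G/H$. \qed

\subsection{Proof of Theorems~\ref{thm:action},~\ref{thm:opp}, and~\ref{thm:planes}}
In each case we attach to the random object a closed subset of $G/H$. The assignment is equivariant and has closed graph, so it is Borel and Theorem~\ref{thm:main} applies.

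For Theorem~\ref{thm:action}, take $\{gH:Hg^{-1}x\cap O=\emptyset\}$. By ergodicity, $Gx$ meets $O$ almost surely, so this set is not $G/H$. Hence it is discrete. Letting $O$ run over the sets of positive measure in a countable base proves both assertions.

For Theorem~\ref{thm:opp}, let $Q_0$ be an indefinite form of determinant $1$ with $H=\SO(Q_0)^\circ$. Take $\{gH:Q_0(g^{-1}\Lambda)\cap I=\emptyset\}$. This is not $G/H$, because $G$ is transitive on $\R^3\setminus\{0\}$. The map $gH\mapsto Q_0\circ g^{-1}$ is a double cover of the space of indefinite forms of determinant $1$, and every nondegenerate indefinite form is proportional to one of these. It remains to let $I$ run over the intervals with rational endpoints.

For Theorem~\ref{thm:planes}(1), take the set of oriented hyperplanes contained in $E$. For part (2), apply Theorem~\ref{thm:action} to the conjugation action on the space of closed subgroups. The discrete sets in Theorem~\ref{thm:action}(1) are invariant under $\Gamma$, since $\Gamma$ fixes the point $x=\Gamma$. So a hyperplane for which density fails has a locally finite $\Gamma$-orbit. \qed

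\end{document}
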